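# Deciding Equalities Between Recursively Computed Terms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that all Herbrand equalities valid in a recursive program can be computed, with global and local variables and with no restriction on assignments. This settles an open problem in program analysis. We derive it from a more general theorem: equivalence is decidable for deterministic macro tree transducers whose nested calls follow a fixed order on the subtrees of each input node. Inputs and parameters may be copied freely. The same method shows that two inequivalent unambiguous linear context-free grammars differ on a word of polynomial length, so their equivalence can be tested in randomized polynomial time. All three results rest on a new zeroness test for recursively defined noncommutative polynomials.

## 1. Introduction

Burghardt [1] studies functions defined by recursion over regular sets of constructor terms. To guide equation solving and program synthesis, he computes descriptions of their values that retain equalities between subterms. These descriptions are upper approximations of no guaranteed precision. We ask what can be computed exactly.

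Whether two such functions agree on *some* input is undecidable, by Post's correspondence problem. Whether they agree on *all* inputs is, for structural recursion with accumulating parameters, the equivalence problem for deterministic macro tree transducers. It has been open since about 1980 [3, 4, 21]. We solve it for a class that contains all recursive imperative programs with uninterpreted operations and nondeterministic branching.

### 1.1 Results

Fix a finite many-sorted signature of input constructors $\sigma:q_1\times\dots\times q_r\to q$. An *input* is a well-sorted ground term. Fix also a finite ranked output signature $\Delta$.

A *recursive system* has finitely many functions $F$, each with one input argument of a given sort and some number $k\ge0$ of parameters. For every constructor $\sigma$ of that sort there is exactly one equation

$$F(\sigma(x_1,\dots,x_r),y_1,\dots,y_k)=E,\qquad E::=y_j\mid f(E,\dots,E)\mid G(x_i,E,\dots,E),$$

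where $f\in\Delta$ and $G$ is a function of the system. This is a total deterministic macro tree transducer [6]. For an input $t$, the expression $F(t,\bar y)$ evaluates to a term over $\Delta$ and $\bar y$.

The system is **ordered** if $i<j$ whenever a call on $x_j$ occurs inside a parameter of a call on $x_i$. The arguments of each constructor may be renumbered to achieve this, provided all functions use the same numbering. Any number of calls on the same $x_i$ is allowed, and parameters may be copied or erased.

Ordered systems include the *basic* systems, in which no call occurs inside a parameter. They also include L-attributed tree transducers: take the inherited attributes as parameters and number the children from right to left.

The *least general generalization* (lgg) of a nonempty set of terms is the most specific term of which all are instances [18].

**Theorem A.** *Given an ordered system and a regular set $L$ of inputs, one can*

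1. *decide whether $F(t,\bar y)=G(t,\bar y)$ for all $t\in L$;*
2. *compute the lgg of $\{F(t):t\in L\}$, if $F$ has no parameters and $L\neq\emptyset$.*

Part 2 gives the best description of a function's range by a single nonlinear pattern.

Next consider programs with recursive procedures, global and local variables, nondeterministic branching, and assignments $y:=s$ and $y:={?}$. Here $s$ is any term over the program variables and uninterpreted operations. An equation between such terms is a *valid Herbrand equality* at a program point if its two sides evaluate to the same term in every execution reaching that point.

**Theorem B.** *For every reachable point of such a program one can compute a substitution $\theta$ such that $s=s'$ is a valid Herbrand equality there if and only if $s\theta=s'\theta$.*

A context-free grammar is *linear* if every right-hand side contains at most one nonterminal.

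**Theorem C.**

1. *Take two linear grammars of total size $n$ in which every word has finitely many derivations. If some word has different numbers of derivations in the two grammars, then some word of length $O(n^5)$ does. Equality of all these numbers can be tested in* coRP. *In particular, language equivalence of unambiguous linear grammars is decidable in randomized polynomial time.*
2. *Equivalence of functions defined by basic systems over a one-sorted input signature is in* coRP.

### 1.2 Previous results

**Transducers.** Equivalence was known to be decidable for:

- deterministic top-down tree transducers (Ésik [7]);
- MSO-definable transducers (Engelfriet and Maneth [5]);
- deterministic top-down tree-to-string transducers (Seidl, Maneth and Kemper [20]), which cover macro tree transducers that never copy a parameter;
- *separated* basic systems, which use disjoint output symbols inside and outside parameters (Courcelle and Franchi-Zannettacci [3]; in polynomial time, Seidl, Palenta and Maneth [21]).

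The authors of [21] identify the last class as the only decidable one known to them that [20] does not cover. Theorem A removes the separation condition and allows nested calls.

**Herbrand equalities.** Programs without procedures were treated by Kildall [12]. With recursion, the known cases were:

- functions without global variables, and equalities to constants (Müller-Olm, Seidl and Steffen [16]);
- unary operations (Gulwani and Tiwari [10]);
- restricted loops and recursion (Godoy and Tiwari [8]);
- right-hand sides with at most one variable occurrence (Petter [17]);
- right-hand sides depending on at most one variable (Schulze Frielinghaus, Petter and Seidl [19]).

The last paper states: "The question whether or not *all* inter-procedurally valid Herbrand equalities can be inferred, is still open." Theorem B answers this question.

**Grammars.** Equivalence of unambiguous context-free grammars is a classical open problem; see Makarov [15]. It is decidable when one language is regular or is known to be contained in the other (Semenov [22]), and for deterministic pushdown automata (Sénizergues [23]). Linear grammars with a marked centre are covered by the theorem of Harju and Karhumäki on multitape automata [11]. We know of no earlier procedure for all unambiguous linear grammars.

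### 1.3 Method

We represent a term by the sum of its paths, which is a noncommutative polynomial. This is in the spirit of the Fox calculus and of the linear interpretations of Gulwani and Necula [9]. Consider the following procedure from [19]:

$$p:\quad \mathbf{skip}\quad\text{or}\quad \big(x:=f(x,x);\ p();\ y:=f(y,y)\big).$$

Let $X$ be the sum of the paths from the root of the final value of $x$ to the occurrences of its initial value. Define $Y$ likewise. Put $h=f_1+f_2$, where $f_i$ denotes a step into argument $i$ of $f$. One more level of recursion maps $(X,Y)$ to $(Xh,hY)$. An inductive proof of $X=Y$ therefore also uses $hX=Xh$.

The invariants are thus linear equations with coefficients on *both* sides of the unknowns. Linear algebra over a division ring, as in [11], does not handle them. Substituting matrices of a fixed size is not obviously enough either, because matrix algebras satisfy polynomial identities. This obstacle is discussed in [15].

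Our main observation concerns any set of two-sided linear equations in $d$ unknowns. It has a subset of at most $d$ equations with the following property: at a solution of the subset, any other equation of the set that fails must fail at a word that is periodic except near its ends. The period and the length of the ends are bounded independently of the solution. Failures at such words can be detected by ordinary linear algebra.

The proof uses the letterplace encoding [13] and a dimension count of the kind used by Lipshitz [14]. We combine it with Cohn's weak algorithm [2] and with a search for inductive invariants as in [20]. The algebraic facts we need are proved below.

## 2. Ordered schemes

Let $\Gamma$ be a finite nonempty alphabet with a fixed linear order. Let $R=\mathbb Q\langle\Gamma\rangle$ be the ring of finite rational linear combinations of words. Write $g(w)$ for the coefficient of the word $w$ in $g\in R$. The word $w$ *occurs* in $g$ if $g(w)\ne0$.

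Fix $d\ge1$. Let $z^1,\dots,z^r$ be vectors of $d$ noncommuting unknowns each. An **ordered form** in these vectors is a rational linear combination of monomials

$$w_0\,z^1_{s_1}\,w_1\,z^2_{s_2}\cdots z^r_{s_r}\,w_r\qquad(w_i\in\Gamma^*,\ 1\le s_i\le d).$$

For $r=0$ this is an element of $R$. For $r=1$ we call it a **linear form** and write its monomials as $uz_sv$. The *degree* of a linear form is the largest $|u|+|v|$ among its monomials, and is $0$ for the zero form.

An **ordered scheme** assigns to each input constructor $\sigma$ of arity $r$ a $d$-tuple $\beta_\sigma$ of ordered forms in $z^1,\dots,z^r$. Every input gets a value in $R^d$:

$$\operatorname{val}\sigma(t_1,\dots,t_r)=\beta_\sigma(\operatorname{val}t_1,\dots,\operatorname{val}t_r).$$

We call the coordinates *registers*. If $\ell$ is a linear form, then $\ell\circ\beta_\sigma$ is an ordered form.

We may also allow monomials that omit some of the vectors $z^i$, as long as the others occur once each and in order. To restore the strict format, add a register whose value is always $1$ and insert it for each omitted argument.

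**Theorem D.** *Given an ordered scheme, a sort $q_0$ and a linear form $o$, it is decidable whether $o(\operatorname{val}t)=0$ for all inputs $t$ of sort $q_0$.*

Sections 3 and 4 prove Theorem D. Sections 5–7 prove Theorems A–C.

## 3. Two-sided linear equations

### 3.1 Windows and shifts

Take commuting variables $\xi_{a,p}$ for $a\in\Gamma$ and $p\ge1$, read as "letter $a$ at place $p$". For $g\in R$ and $0\le i\le j$ define the *window*

$$g[i,j]=\sum_{a_1\cdots a_{j-i}\in\Gamma^{j-i}}g(a_1\cdots a_{j-i})\,\xi_{a_1,i+1}\cdots\xi_{a_{j-i},j}.$$

For words $u,v$ with $|u|+|v|\le j-i$ we have

$$(ugv)[i,j]=u[i,i+|u|]\cdot g[i+|u|,j-|v|]\cdot v[j-|v|,j].\tag{1}$$

We need a formal version of (1) in which places are counted separately from the two ends. Let $C$ be the commutative polynomial ring over $\mathbb Q$ in variables $\lambda_{a,p}$ and $\rho_{a,p}$, for $a\in\Gamma$ and $p\ge1$. Let $C_N$ be the subring generated by the variables with $p\le N$. For $w=a_1\cdots a_m$ put

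$$\lambda_i(w)=\lambda_{a_1,i+1}\cdots\lambda_{a_m,i+m},\qquad \rho_j(w)=\rho_{a_m,j+1}\cdots\rho_{a_1,j+m}.$$

Consider the free $C$-module with basis $Z_{s,i,j}$, where $1\le s\le d$ and $i,j\ge0$. The **shift** $\ell^{i,j}$ of a linear form $\ell$ is the element of this module defined by

$$(uz_sv)^{i,j}=\lambda_i(u)\,\rho_j(v)\,Z_{s,\,i+|u|,\,j+|v|}$$

and $\mathbb Q$-linearity. Call the shift *$N$-bounded* if $i,j\le N-\deg\ell$. It then has coefficients in $C_N$ and involves only basis elements whose last two indices are at most $N$.

**Definition.** Let $J$ be a finite set of linear forms and let $N\ge1$. Write $J\vdash_N\ell$ if there is an identity

$$\sum_{i,j}c_{ij}\,\ell^{i,j}=\sum_{\ell'\in J}\sum_{i,j}c_{\ell',i,j}\,(\ell')^{i,j}\tag{2}$$

in which all shifts are $N$-bounded, all coefficients lie in $C_N$, and some $c_{ij}$ is nonzero.

If $J\vdash_N\ell$, the same holds for larger $J$ and larger $N$. Write $J\vdash\ell$ if $J\vdash_N\ell$ for some $N$.

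**Lemma 1.**

1. *Let $\ell_0,\dots,\ell_d$ be linear forms of degree at most $e$, where $e\ge1$. Then $\{\ell_0,\dots,\ell_{k-1}\}\vdash_{4de}\ell_k$ for some $0\le k\le d$.*
2. *Every set $A$ of linear forms has a subset $J$ of size at most $d$ such that $J\vdash\ell$ for all $\ell\in A$.*

*Proof.* (1) Put $h=3de$ and $N=4de$. The $(d+1)h^2$ shifts $\ell_k^{i,j}$ with $0\le i,j<h$ are $N$-bounded. They lie in the free $C_N$-module on the $Z_{s,i,j}$ with $i,j<h+e$. Its rank is

$$d(h+e)^2=h^2\Big(d+\frac23+\frac1{9d}\Big)<(d+1)h^2.$$

So the shifts are linearly dependent over the fraction field of $C_N$. Clear denominators, and let $k$ be the largest index for which a shift of $\ell_k$ has a nonzero coefficient. This gives (2).

(2) Choose $\ell_0,\ell_1,\ldots\in A$ with $\{\ell_0,\dots,\ell_{k-1}\}\nvdash\ell_k$ for as long as possible. By (1), at most $d$ forms are chosen. Let $J$ consist of them. ∎

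### 3.2 Failures occur at almost periodic words

Call a word **$b$-simple** if it belongs to $uv^*u'$ for some words $u,v,u'$ of length at most $b$, with $v$ nonempty.

**Lemma 2.** *Suppose $J\vdash_N\ell$, and let $z\in R^d$ satisfy $\ell'(z)=0$ for all $\ell'\in J$. Then either $\ell(z)=0$ or a $2N$-simple word occurs in $\ell(z)$.*

*Proof.* Suppose $g=\ell(z)\ne0$. Let $m$ be the least length of a word occurring in $g$. Let $w=w_1\cdots w_m$ be the lexicographically greatest word of that length occurring in $g$. We show that $w$ is $2N$-simple. This is clear if $m\le2N$, so assume $m>2N$.

Take an identity (2). Let $k$ be the least value of $i+j$ with $c_{ij}\ne0$, and put $n=m+k$. Define a ring homomorphism $\varphi$ on $C_N$ by

$$\varphi(\lambda_{a,p})=\xi_{a,p},\qquad \varphi(\rho_{a,p})=\xi_{a,n+1-p}.$$

Since $n>2N$, distinct variables have distinct images, so $\varphi$ is injective. Its image involves no place $p$ with $N<p\le n-N$.

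Apply $\varphi$ to the coefficients in (2), and replace each $Z_{s,i,j}$ by $z_s[i,n-j]$. By (1), an $N$-bounded shift $(\ell')^{i,j}$ of any form $\ell'$ becomes $\ell'(z)[i,n-j]$. The right side of (2) therefore vanishes, and

$$\sum_{i,j}\varphi(c_{ij})\,g[i,n-j]=0.$$

A window with $i+j>k$ has length less than $m$ and is zero. Hence

$$\sum_{i+j=k}\varphi(c_{ij})\,g[i,i+m]=0.\tag{3}$$

Every summand with $c_{ij}\ne0$ is a nonzero polynomial, and there is at least one such summand.

Order the variables by putting $\xi_{a,p}>\xi_{a',p'}$ if $p<p'$, or if $p=p'$ and $a>a'$. Use the induced lexicographic order on monomials. For every $i$, the leading monomial of $g[i,i+m]$ is $w[i,i+m]$.

Since the sum (3) is zero, two of its nonzero summands have the same leading monomial. Let their indices be $(i,j)$ and $(i',j')$, with $i<i'$. Then

$$\alpha\cdot w[i,i+m]=\alpha'\cdot w[i',i'+m],$$

where the monomials $\alpha,\alpha'$ involve no place $p$ with $N<p\le n-N$. Both windows cover all these places, because $i,j,i',j'\le N$. Comparing the variables at each such place gives

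$$w_{p-i}=w_{p-i'}\qquad(N<p\le n-N).$$

Thus the factor $w_{N-i'+1}\cdots w_{n-N-i}$ has period $i'-i$, which lies between $1$ and $N$. It is preceded by $N-i'\le N$ letters and followed by $N-j\le N$ letters. Moving an incomplete last period into the suffix shows that $w$ is $2N$-simple. ∎

### 3.3 Such failures can be detected

**Lemma 3.** *Given an ordered scheme, a sort $q$, a linear form $\ell$ and a number $b$, one can decide whether a $b$-simple word occurs in $\ell(\operatorname{val}t)$ for some input $t$ of sort $q$.*

*Proof.* Treat each of the finitely many triples $(u,v,u')$ separately. Form a nondeterministic automaton from a path labelled $u$, a cycle labelled $v$ at its endpoint, and a path labelled $u'$ leaving that endpoint. It has $s=|u|+|v|+|u'|\le3b$ states. It accepts exactly $uv^*u'$, and each accepted word has exactly one accepting run.

Let $B_a$ be its transition matrix for the letter $a$. Let $K=\mathbb Q(\tau)$, and let $\eta:R\to K^{s\times s}$ be the $\mathbb Q$-algebra homomorphism with $\eta(a)=\tau B_a$. The (initial, final) entry of $\eta(g)$ is

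$$\sum_{i\ge0}g(uv^iu')\,\tau^{|uv^iu'|}.$$

The exponents are distinct. So this entry is nonzero exactly when a word of $uv^*u'$ occurs in $g$.

Apply $\eta$ to all registers and coefficients. The values now lie in the $K$-space $W=(K^{s\times s})^d$ of dimension $ds^2$. Each $\beta_\sigma$ becomes a $K$-multilinear map $W^r\to W$. The entry to be tested is a $K$-linear functional of $\eta(\operatorname{val}t)$.

For each sort $q'$, let $W_{q'}^h$ be the span of the vectors $\eta(\operatorname{val}t)$ for inputs $t$ of sort $q'$ and height at most $h$. By multilinearity, the spaces at stage $h+1$ are determined by those at stage $h$ and can be computed from bases of them. The spaces increase with $h$ and have bounded dimension. So at some stage none changes, and then none changes again. It remains to test the functional on a basis of the final space for $q$. ∎

## 4. Products and the decision procedure

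We next show that an ordered identity between independent arguments follows from linear identities on the single arguments. The first lemma is a form of Cohn's trivialization of relations [2].

**Lemma 4.** *Let $\mathcal F\subseteq R^{1\times p}$ and $\mathcal G\subseteq R^{p\times1}$ satisfy $fg=0$ for all $f\in\mathcal F$ and $g\in\mathcal G$. Then there is an invertible $P\in R^{p\times p}$ such that, for each coordinate $i$, either $(fP)_i=0$ for all $f\in\mathcal F$, or $(P^{-1}g)_i=0$ for all $g\in\mathcal G$.*

*Proof.* Order words by length and then lexicographically. This is a well-order. The leading word of a product of nonzero polynomials is the product of their leading words.

Use induction on $p$. If $\mathcal G$ has no nonzero element, take $P=I$. Otherwise fix a nonzero $g\in\mathcal G$.

Suppose that, for some $i\neq j$, the leading word of $g_i$ equals $u$ times the leading word of $g_j$. Subtract a rational multiple of $ug_j$ from $g_i$ to cancel that word. This is an invertible row operation, and it lowers the leading word of $g_i$ or makes $g_i$ zero. After finitely many such steps, no leading word of an entry is a suffix of the leading word of another entry.

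Apply the same operations to all of $\mathcal G$ and the inverse column operations to all of $\mathcal F$. All products remain zero, and $g$ remains nonzero.

For any $f\in\mathcal F$, the nonzero products $f_ig_i$ now have pairwise distinct leading words. Their sum is zero, so there are none. Hence all $f\in\mathcal F$ vanish in every coordinate where $g$ is nonzero. Delete these coordinates from all rows and columns. The products remain zero, and the induction hypothesis applies to the remaining coordinates. ∎

**Lemma 5.** *Let $r\ge1$ and $V_1,\dots,V_r\subseteq R^d$. An ordered form $\beta$ that vanishes on $V_1\times\dots\times V_r$ equals, as a formal polynomial, a finite sum of products*

$$\ell_1(z^1)\cdots\ell_r(z^r)$$

*of linear forms, where in each product some factor $\ell_i$ vanishes on $V_i$.*

*Proof.* The case $r=1$ is immediate. For $r>1$, split each monomial after its first unknown to write

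$$\beta=F(z^1)\,G(z^2,\dots,z^r),$$

with $F$ a row of linear forms and $G$ a column of ordered forms. Apply Lemma 4 to $F(V_1)$ and $G(V_2\times\dots\times V_r)$. We obtain

$$\beta=\sum_i(FP)_i\,(P^{-1}G)_i.$$

Each $(FP)_i$ is a linear form and each $(P^{-1}G)_i$ is an ordered form. If $(FP)_i$ vanishes on $V_1$, expand $(P^{-1}G)_i$ into monomials, each of which is a product of linear forms. Otherwise $(P^{-1}G)_i$ vanishes on $V_2\times\dots\times V_r$, and the induction hypothesis applies to it. ∎

### Proof of Theorem D

Let $V_q$ be the set of values of the inputs of sort $q$. If $o$ does not vanish on $V_{q_0}$, enumerating inputs finds a counterexample. We show that otherwise there is a finite certificate that can be checked.

A **certificate** consists of a number $N$ and finite sets $J_q$ of linear forms, with $o\in J_{q_0}$, together with witnesses for the following conditions. They are required for every constructor $\sigma:q_1\times\dots\times q_r\to q$ and every $\ell\in J_q$.

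- If $r=0$, then $\ell(\beta_\sigma)=0$.
- If $r\ge1$, then $\ell\circ\beta_\sigma$ is written as a sum of products $\ell_1(z^1)\cdots\ell_r(z^r)$ of linear forms. In each product one factor $\ell_i$ is marked, and
  - (a) an identity (2) showing $J_{q_i}\vdash_N\ell_i$ is given;
  - (b) no $2N$-simple word occurs in $\ell_i(z)$ for any $z\in V_{q_i}$.

Condition (b) is decidable by Lemma 3. The other conditions are explicit polynomial identities and bounds. So we can enumerate candidate certificates and check each one.

*Soundness.* Suppose a certificate exists. We show by induction on inputs $t$ of sort $q$ that $\ell(\operatorname{val}t)=0$ for all $\ell\in J_q$. For constants this is the first condition.

Let $t=\sigma(t_1,\dots,t_r)$ with $r\ge1$, and consider a marked factor $\ell_i$ in the decomposition of $\ell\circ\beta_\sigma$. By induction, all forms in $J_{q_i}$ vanish at $\operatorname{val}t_i$. By (a) and Lemma 2, $\ell_i(\operatorname{val}t_i)$ is zero or contains a $2N$-simple word. By (b), it is zero. So every product in the decomposition vanishes, and $\ell(\operatorname{val}t)=0$. In particular, $o$ vanishes on $V_{q_0}$.

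*Completeness.* Suppose $o$ vanishes on $V_{q_0}$. Let $A_q$ be the set of all linear forms that vanish on $V_q$. Choose $J_q\subseteq A_q$ by Lemma 1(2), and add $o$ to $J_{q_0}$.

Let $\ell\in J_q$ and $\sigma:q_1\times\dots\times q_r\to q$. Then $\ell\circ\beta_\sigma$ vanishes on $V_{q_1}\times\dots\times V_{q_r}$. For $r=0$ this is the first condition. For $r\ge1$, decompose it by Lemma 5 and mark in each product a factor $\ell_i\in A_{q_i}$.

By the choice of $J_{q_i}$ we have $J_{q_i}\vdash\ell_i$. There are finitely many marked factors, so one $N$ gives (a) for all of them. Condition (b) holds because $\ell_i$ vanishes on $V_{q_i}$.

Running the search for a counterexample and the search for a certificate in parallel therefore decides the problem. ∎

## 5. Recursive systems: proof of Theorem A

**Removing $L$.** Refine the input sorts by the states of a complete deterministic bottom-up automaton for $L$, and copy the constructors and functions accordingly. Add a new sort with one unary constructor from each accepting sort. On this new sort, each function passes to its copy on the single child. The system remains ordered. So we may assume that $L$ is the set of all inputs of one sort.

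**Encoding terms.** For each $f\in\Delta$ of arity $m$, put letters $f_0,f_1,\dots,f_m$ into $\Gamma$. We may assume that $\Delta$ is nonempty. For a term $s$ over $\Delta$ and $y_1,\dots,y_k$, define $P_0(s),\dots,P_k(s)\in R$ by

$$P_j(y_i)=\delta_{ij},\qquad P_j(f(s_1,\dots,s_m))=\delta_{0j}\,f_0+\sum_{i=1}^m f_i\,P_j(s_i).\tag{4}$$

For a word $w$, define the left quotient $w^{-1}g$ by $(w^{-1}g)(v)=g(wv)$.

The tuple $(P_0(s),\dots,P_k(s))$ determines $s$. Indeed, $s=y_j$ exactly when $P_j(s)$ has constant term $1$. Otherwise the root of $s$ is the unique $f$ for which the one-letter word $f_0$ occurs in $P_0(s)$. The encodings of the arguments are then $P_j(s_i)=f_i^{-1}P_j(s)$, and induction applies.

Induction on $s$ also gives the substitution rule

$$P_j\big(s[y_1:=s_1,\dots,y_k:=s_k]\big)=\delta_{0j}\,P_0(s)+\sum_{l=1}^kP_l(s)\,P_j(s_l).\tag{5}$$

**The scheme.** Use one register $z_{F,j}$ for each function $F$ with $k$ parameters and each $0\le j\le k$. Its intended value at $t$ is $P_j(F(t,\bar y))$. It is $0$ if $t$ has the wrong sort for $F$.

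Extend $P_j$ to right-hand sides by (4) and

$$P_j\big(G(x_i,E_1,\dots,E_m)\big)=\delta_{0j}\,z^i_{G,0}+\sum_{l=1}^m z^i_{G,l}\,P_j(E_l).$$

For the equation $F(\sigma(\bar x),\bar y)=E$, let the $(F,j)$ entry of $\beta_\sigma$ be $P_j(E)$. By (5) and induction on inputs, all registers have their intended values.

The unknowns in a monomial of $P_j(E)$ correspond, from left to right, to the calls along one downward path in $E$. Since the system is ordered, their superscripts strictly increase. After adding the unit register of Section 2, we have an ordered scheme.

**Part 1.** The functions $F$ and $G$ agree on $L$ exactly when all the forms $z_{F,j}-z_{G,j}$ vanish on the values of $L$. This is decidable by Theorem D.

**Part 2.** We first show that left quotients and constant terms of registers can be added as new registers. Let $\varepsilon(g)$ be the constant term of $g$. The map $\varepsilon$ is a ring homomorphism, and for a letter $a$,

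$$a^{-1}(g_1\cdots g_m)=\sum_{i=1}^m\varepsilon(g_1)\cdots\varepsilon(g_{i-1})\,(a^{-1}g_i)\,g_{i+1}\cdots g_m.$$

Apply these rules to each monomial of $\beta_\sigma$. They preserve the order of the factors. So the registers $z_s$, $\varepsilon(z_s)$ and $a^{-1}z_s$ again form an ordered scheme. By iteration, any given quotient $w^{-1}z_s$ and any given coefficient $z_s(w)$ can be made a register.

Now let $\pi$ be a term with variables. For a position $p$ of $\pi$, let $w_p$ be the word of letters $f_i$ along the path to $p$. A ground term $s$ is an instance of $\pi$ exactly when both of the following hold.

- $P_0(s)$ has coefficient $1$ at $w_pf_0$ whenever $\pi$ has the symbol $f$ at $p$.
- $w_p^{-1}P_0(s)=w_{p'}^{-1}P_0(s)$ whenever $\pi$ has the same variable at $p$ and $p'$.

The first condition says that $s$ has the required symbols. Given the first, the second says that the subterms at $p$ and $p'$ are equal. For $s=F(t)$, these are finitely many linear equations in the enlarged set of registers. So Theorem D decides whether every $F(t)$ with $t\in L$ is an instance of $\pi$.

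Start with $\pi=F(t_0)$ for some $t_0\in L$. While the test fails, find by enumeration a value $F(t)$ that is not an instance of $\pi$, and replace $\pi$ by the lgg of $\pi$ and $F(t)$. Each step makes $\pi$ strictly more general. A term has finitely many generalizations up to renaming, so the process stops. The final $\pi$ generalizes the whole range and is the lgg of a subset of it. It is therefore the lgg of the range. ∎

*Remark.* The same refinement of sorts handles regular look-ahead. Part 1 also extends to partial deterministic transducers. Their domains are effectively regular [6], so one compares the domains, fills in the missing equations with a dummy constant, and tests equivalence on the common domain.

## 6. Recursive programs: proof of Theorem B

We use the program model of [19], with local variables. Values are ground terms over a finite signature $\Omega$ that contains a constant $c$. The variables are $y_1,\dots,y_k$, and each is global or local.

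Each procedure is a finite control-flow graph with an entry and an exit. An edge carries an assignment $y_i:=s$, an assignment $y_i:={?}$ of an arbitrary value, or a call $p()$. A called procedure starts with the current values of all variables. On return, the local variables are restored. Value parameters, results and fresh local variables can be expressed with additional assignments.

Initial values are arbitrary. Equivalently, all variables start at $c$, and a new main procedure assigns $?$ to each of them before calling the old one.

We describe executions as inputs. For each program point $v$ there are two sorts:

- $S_v$, for executions from the entry of the procedure containing $v$ to $v$, in which all calls have returned;
- $T_v$, for executions from the start of the program to $v$, in which calls may be pending.

There is also a sort $\mathit{Val}$ with the constructors of $\Omega$ and the function

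$$\mathit{Id}(f(x_1,\dots,x_m))=f(\mathit{Id}(x_1),\dots,\mathit{Id}(x_m)).$$

On each execution sort there are functions $F_1,\dots,F_k$; we omit the sort from their names. The term $F_j(x,\bar y)$ will be the value of variable $j$ after the execution $x$, started from the values $\bar y$. Write $H_j=F_j(x,\bar y)$.

The empty execution is a constant of sort $S_v$ for each procedure entry $v$, and a constant of sort $T_v$ for the main entry. On these constants, $F_j$ returns $y_j$.

For each edge from $v$ to $v'$ and each $U\in\{S,T\}$, add a constructor of result sort $U_{v'}$ as follows.

| Edge | Arguments | Right-hand side for $F_j$ |
|---|---|---|
| $y_i:=s$ | $x:U_v$ | $s[\bar y:=\bar H]$ if $j=i$, otherwise $H_j$ |
| $y_i:={?}$ | $x':\mathit{Val},\ x:U_v$ | $\mathit{Id}(x')$ if $j=i$, otherwise $H_j$ |
| $p()$ | $x':S_{\mathrm{exit}(p)},\ x:U_v$ | $F_j(x',H_1,\dots,H_k)$ if $y_j$ is global, otherwise $H_j$ |

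For each edge labelled $p()$ that leaves $v$, also add a constructor $T_v\to T_{\mathrm{entry}(p)}$, with right-hand side $H_j$ for $F_j$. It represents a call that has not returned.

The last step of a nonempty execution is an assignment, the return from a call, or the entry into a call. These are exactly the cases above. By induction, the inputs of sort $T_v$ therefore represent exactly the executions reaching $v$, and the functions $F_j$ compute their final states. The only nesting places calls on the second argument $x$ inside a call on the first argument $x'$. So the system is ordered.

Add a tuple symbol to the output signature. Add a unary root constructor over $T_v$, with a function that returns

$$\langle F_1(x,c,\dots,c),\dots,F_k(x,c,\dots,c)\rangle.$$

Its range is the set of states reachable at $v$. Theorem A(2) computes their lgg $\langle\pi_1,\dots,\pi_k\rangle$. Let $\theta$ map $y_j$ to $\pi_j$.

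If $s\theta=s'\theta$, then $s=s'$ holds in every reachable state, since each is an instance of $\theta$. Conversely, suppose $s=s'$ holds in every reachable state. Then $s$ and $s'$ have a most general unifier $\gamma$, and every reachable state is an instance of $\langle y_1\gamma,\dots,y_k\gamma\rangle$. The lgg is then also an instance of this tuple, so $s\theta=s'\theta$. ∎

## 7. Polynomial bounds: proof of Theorem C

Call a scheme *unary* if it has one sort and all its constructors have arity $0$ or $1$. The *length* of an input is its number of unary constructors. Forms are given as explicit lists of monomials with rational coefficients.

**Proposition 6.** *Take a unary scheme with $d$ registers whose linear forms have degree at most $e$, where $e\ge1$. Let $o$ be a linear form of degree $0$. If $o(\operatorname{val}t)\ne0$ for some input $t$, then this holds for an input of length less than $576\,d^5e^2$. Whether $o$ vanishes on all values can be tested in* coRP.

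*Proof.* Let $t=\sigma_1\sigma_2\cdots\sigma_m(c)$ be a shortest input with $o(\operatorname{val}t)\ne0$. We may assume $m\ge d$. The forms

$$\ell_i=o\circ\beta_{\sigma_1}\circ\dots\circ\beta_{\sigma_i}\qquad(0\le i\le d)$$

have degree at most $de$. By Lemma 1(1), there is a $k\le d$ such that $\{\ell_0,\dots,\ell_{k-1}\}\vdash_N\ell_k$ with $N=4d^2e$.

Put $z=\operatorname{val}(\sigma_{k+1}\cdots\sigma_m(c))$. For $i<k$, the polynomial $\ell_i(z)$ is the output on an input shorter than $t$, so it is zero. By Lemma 2, a $b$-simple word occurs in $\ell_k(z)=o(\operatorname{val}t)$, where $b=8d^2e$.

Take the triple $(u,v,u')$ for this word and apply the construction of Lemma 3. The space $W$ has dimension at most $d(3b)^2=576\,d^5e^2$, and the functional tested there is nonzero at $t$.

Consider the span of the images of the inputs of length at most $h$. It is nonzero for $h=0$, since otherwise all images would be zero. It grows strictly until it becomes stationary, so it is stationary by $h=\dim W-1$. The functional is therefore nonzero on some input of length less than $\dim W$. That input has nonzero output, which proves the bound.

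For the algorithm, put $M=576\,d^5e^2$. Let $D$ be $Me$ plus the largest word length in the value of a constant. Scale $o$ and each $\beta_\sigma$ to have integer coefficients; this does not change which outputs vanish. With new central variables $\zeta_{\sigma,i}$, define

$$g_0=\sum_{c\text{ constant}}\zeta_{c,0}\,\beta_c,\qquad g_i=\sum_{\sigma\text{ unary}}\zeta_{\sigma,i}\,\beta_\sigma(g_{i-1}).$$

Distinct inputs of length $i$ receive distinct monomials in the $\zeta$. So all outputs vanish exactly when the commutative polynomials $o(g_i)[0,n]$ vanish for all $i<M$ and $n\le D$. Their degrees are at most $M+D$.

Choose the $\xi$ and $\zeta$ independently and uniformly from $\{1,\dots,2(M+D)\}$. Using (1), compute all windows $[p,p']$ with $0\le p\le p'\le D$ of the entries of $g_i$ from those of $g_{i-1}$. There are polynomially many windows, and each stage adds polynomially many bits to the numbers involved. By the Schwartz–Zippel lemma, a nonzero polynomial is detected with probability at least $1/2$. ∎

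**Proof of Theorem C(1).** Take the disjoint union of the two grammars and delete all rules that occur in no complete derivation from a start symbol. Split the remaining rules into the forms

$$A\to aB,\qquad A\to Ba,\qquad A\to B,\qquad A\to\epsilon.$$

This preserves the numbers of derivations and leaves $d=O(n)$ nonterminals. The rules $A\to B$ form no cycle, because every word has finitely many derivations. Their adjacency matrix $U$ is therefore nilpotent.

Let $S_m\in R^d$ list, for each nonterminal, the sum of the words of length $m$ derived from it, counted with multiplicity. Then

$$S_0=US_0+c,\qquad S_{m+1}=US_{m+1}+\Phi(S_m).$$

Here $c$ records the rules $A\to\epsilon$. The $A$-entry of $\Phi(z)$ has a summand $az_B$ for each rule $A\to aB$ and a summand $z_Ba$ for each rule $A\to Ba$.

Thus $S_m$ is the value of the unique input of length $m$ in the unary scheme with constant $(I-U)^{-1}c$ and transition $(I-U)^{-1}\Phi$. This scheme has $e=1$ and is computable in polynomial time. Apply Proposition 6 with $o$ equal to the difference of the two start registers.

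For unambiguous grammars all multiplicities are $0$ or $1$, so equality of multiplicities is equality of languages. ∎

**Proof of Theorem C(2).** Construct the scheme of Section 5, at first without the unit register. Since the system is basic, each monomial contains at most one unknown. Fix an input constant $c$; if there is none, there are no inputs. For $r\ge1$,

$$\operatorname{val}\sigma(t_1,\dots,t_r)=\sum_{i=1}^r\operatorname{val}\sigma(c,\dots,c,t_i,c,\dots,c)-(r-1)\operatorname{val}\sigma(c,\dots,c),$$

where $t_i$ stands in position $i$.

Call an input a *comb* if it is obtained from a constant by operations $t\mapsto\sigma(c,\dots,c,t,c,\dots,c)$. These operations act on values as affine maps over $\mathbb Q$. By the identity above and induction, every value is a rational affine combination of values of combs. It therefore suffices to test the forms $z_{F,j}-z_{G,j}$ on combs.

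After adding the unit register, the combs are the inputs of a unary scheme. This scheme has polynomial size, because $P_j(E)$ has at most one monomial for each node of $E$. Proposition 6 applies. ∎

## 8. What remains open

Theorem B settles the interprocedural Herbrand equality problem in full, but we give no complexity bound for it or for Theorem A.

We do not settle equivalence of arbitrary macro tree transducers. Lemma 5 needs the arguments to vary independently and to occur in one common order. It does not apply to a call on $x_i$ nested inside another call on $x_i$, or to two transducers with incompatible nesting orders. Equivalence of unambiguous context-free grammars beyond the linear case also remains open.
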